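\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand\bE{\mathbb{E}}
\newcommand\bI{\mathbb{I}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Aleksandrov estimates for stochastic convolutions]
{On Aleksandrov estimates for stochastic convolutions with measurable coefficients}
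\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parabolic Aleksandrov estimate for stochastic convolutions with fractional, heat, and wave kernels. The coefficients are only predictable, the diffusion may degenerate, and the exponent of summability depends only on the dimension and the kernel. It follows that stochastic Volterra, heat, and wave equations with bounded Borel coefficients and uniformly nondegenerate diffusion have weak solutions.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq1$ and a filtered probability space $(\Omega,\cF,\cF_t,P)$ satisfying the usual conditions. Suppose that $dx_t=\sigma_t\,dw_t+b_t\,dt$ in $\bR^d$, with progressively measurable coefficients, and put
$$
a_t=\sigma_t\sigma_t^*,\quad A=E\int_0^1\tr a_t\,dt,\quad B=E\int_0^1|b_t|\,dt .
$$
Krylov's parabolic version of Aleksandrov's estimate (\cite{Kr74}, \cite{Kr86}; see Section 1.1 of \cite{Kr26}) says that for Borel $f\geq0$
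\begin{equation}\label{classical}
E\int_0^1(\det a_t)^{1/(d+1)}f(t,x_t)\,dt\leq N(d)(A+B^2)^{d/(2d+2)}\|f\|_{L_{d+1}} .
\end{equation}
It requires neither regularity nor nondegeneracy. This estimate is the reason why nondegenerate It\^o equations with Borel coefficients have solutions \cite{Kr77}. In \cite{Kr23} it is the starting point of a scale invariant theory of processes with moderated drift. For uniformly elliptic equations the best exponent of summability was recently found in \cite{CTW} and \cite{HW}.

The classical proofs of \eqref{classical} apply It\^o's formula to convex functions related to the Monge--Amp\`ere equation. They give nothing for processes that are not semimartingales, such as solutions of the stochastic heat equation
\begin{equation}\label{she}
\partial_tu=\partial_x^2u+b(u)+\sigma(u)\dot W,\quad x\in\bR,
\end{equation}
with space-time white noise, or of the Volterra equation
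\begin{equation}\label{sve}
x_t=x_0+\int_0^t(t-s)^{H-1/2}\big(\sigma(x_s)\,dw_s+b(x_s)\,ds\big).
\end{equation}
For these equations the drift can be taken measurable (see, for instance, \cite{BGP}), but the existence theorems \cite{Sh}, \cite{ACLP} require $\sigma$ to be continuous. Han \cite{Ha} has recently proved uniqueness in law for the heat equation with nondegenerate H\"older continuous $\sigma$. Densities are obtained by the Malliavin calculus or by freezing the coefficients, as in Fournier and Printems \cite{FP}, Debussche and Romito \cite{DR}, and Bally and Caramellino \cite{BC}. This takes a H\"older or at least a logarithmic modulus of continuity.

The results closest to ours concern kinetic processes $(x_t,\int_0^tx_s\,ds)$. Hao and Zhang \cite{HZ} proved a Krylov estimate for them with uniformly nondegenerate progressively measurable coefficients. Analytic forms of the kinetic Aleksandrov estimate are given in \cite{LMM} and \cite{LMMNSZ}.

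Here we show that \eqref{classical}, with a larger exponent in place of $d+1$, holds for a wide class of stochastic convolutions (Theorem \ref{main}). For example, if $u$ is a mild solution of $\partial_tu=\partial_x^2u+b+\sigma\dot W$ with {\em arbitrary\/} predictable real $\sigma,b$ bounded by one, then
$$
E\int_0^1\!\!\int_0^1|\sigma(t,x)|f(t,x,u(t,x))\,dxdt\leq N\|f\|_{L_p},
$$
where $p$ and $N$ are absolute constants. As far as we know, this is new even if $1/2\leq\sigma\leq1$ and $b=0$. It yields weak solutions of \eqref{she} and \eqref{sve} with Borel coefficients (Theorem \ref{existence}). The same method gives a density at every fixed point under a square Dini condition (Theorem \ref{dini}). We do not find the best $p$, and we do not treat uniqueness.

At a fixed point a stochastic convolution is the terminal value of a semimartingale. In Section \ref{sec3} we show that such a value has a density if the changes of its variance from one scale to the next are square summable. In Section \ref{sec4} we show, path by path, that this is so at most points. Square summability as a test for absolute continuity goes back to Kakutani, and its use here is modeled on Fefferman, Kenig, and Pipher \cite{FKP}. Lemma \ref{bellman} is in the spirit of Neveu's martingale proof of hypercontractivity \cite{Ne} and of the Bakry--\'Emery interpolation. We also borrow from harmonic analysis the shifted dyadic partitions and Rubio de Francia's device of iterating maximal operators.

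We write $I_\Gamma$ for indicators, $\bI$ for the unit matrix, and $\bS_+$ for the set of positive definite $d\times d$-matrices. Inequalities between symmetric matrices are inequalities of quadratic forms. For a positive definite $\Sigma$, a vector $y$, and a symmetric matrix $H$ we set
$$
|y|_\Sigma=|\Sigma^{-1/2}y|,\quad |H|_\Sigma=|\Sigma^{-1/2}H\Sigma^{-1/2}|,
$$
with the Hilbert--Schmidt norm on the right. These quantities do not depend on the choice of linear coordinates. The letter $N$ stands for constants that may change from line to line. Within a proof they depend only on the parameters named in the statement.

\section{Main assumption and main result}

Fix integers $n\geq0$ and $m,\kappa\geq1$. Points of $\bR^{1+n}$ are written as $z=(t,x)$, with no $x$ if $n=0$. For $\rho>0$ put $\rho\circ z=(\rho^\kappa t,\rho x)$. By $\osc_\eps\phi(z)$ we mean the oscillation of $\phi$ over the cube $z+(-\eps,\eps)^{1+n}$.

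Let $g=(g^1,\dots,g^m)$ be a Borel function on $\bR^{1+n}$ vanishing for $t\leq0$, and set $\hat g=gI_{2^{-\kappa}<t\leq1}$. The following is assumed from now on.

\begin{assumption}\label{kernel}
(i) There are $h_1,\dots,h_m>0$ such that for all $\rho>0$ and $z$
$$
g^i(\rho\circ z)=\rho^{h_i-(\kappa+n)/2}g^i(z).
$$

(ii) The functions $\hat g^1,\dots,\hat g^m$ are linearly independent in $L_2$.

(iii) There is a constant $K_0$ such that for all $z$ and $\eps\in(0,1]$
\begin{equation}\label{tame}
|\hat g(z)|\leq K_0e^{-|z|},\quad \int_{\bR^{1+n}}e^{|z|}\osc_\eps\hat g(z)\,dz\leq K_0\eps .
\end{equation}
\end{assumption}

Note that $gI_{t\leq1}\in L_1\cap L_2$. When we say that a constant depends on $g$, we include $n,m,\kappa$.

\begin{example}
The assumption holds for

(a) the fractional kernel $t^{H-1/2}$ with any $H>0$ ($n=0$, $\kappa=1$, $h_1=H$);

(b) the heat kernel $(4\pi t)^{-1/2}e^{-x^2/(4t)}$ ($n=1$, $\kappa=2$, $h_1=1/2$);

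(c) the wave kernel $(1/2)I_{|x|<t}$ ($n=1$, $\kappa=1$, $h_1=1$);

(d) the kernel $(1,t,\dots,t^{m-1})$ of Kolmogorov chains ($n=0$, $\kappa=1$, $h_i=i-1/2$). The kinetic case is $m=2$.
\end{example}

Let $W$ be an $\bR^d$-valued white noise on $(0,\infty)\times\bR^n$ relative to $\cF_t$ (see \cite{Wa}; for $n=0$ it is $dw_t$). On the strip $0<t<1$ take predictable fields $\sigma(z)$ and $b(z)$, with values in the $d\times d$-matrices and in $\bR^d$, respectively. Put $a=\sigma\sigma^*$ and $Q=(0,1)^{1+n}$, and suppose that
$$
A:=\sup_{x\in\bR^n}E\int_{Q+(0,x)}\tr a\,dz<\infty,\quad
B:=\sup_{x\in\bR^n}E\int_{Q+(0,x)}|b|\,dz<\infty .
$$
Let $X_0(z)$ be any jointly measurable, $\cF_0$-measurable field with values in $\bR^{md}=\bR^m\otimes\bR^d$. Then
\begin{equation}\label{field}
X(z)=X_0(z)+\int_0^t\!\!\int_{\bR^n}g(z-z')\otimes\big(\sigma(z')\,W(dz')+b(z')\,dz'\big)
\end{equation}
is defined for almost all $z$ in the strip, and we take a jointly measurable version.

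\begin{theorem}\label{main}
There are $p_0,N<\infty$, depending only on $d$ and $g$, such that for any $p\in[p_0,\infty)$ and Borel $f\geq0$ on $Q\times\bR^{md}$
\begin{equation}\label{mainest}
E\int_Q(\det a(z))^{1/(d+1)}f(z,X(z))\,dz\leq N(A+B^2)^{\frac d{d+1}-\frac{md}{2p}}\|f\|_{L_p(Q\times\bR^{md})}.
\end{equation}
\end{theorem}

The proof is given in Section \ref{sec5}.

\begin{remark}
For $n=0$, $g=1$, and $p=d+1$, inequality \eqref{mainest} would read exactly as \eqref{classical}. The integration in $z$ cannot be dropped. Already for $g=1$ and continuous nondegenerate coefficients the distribution at a fixed time can be singular \cite{FK}.
\end{remark}

\section{Preliminary results}\label{sec3}

For $\beta,\beta'\in\bS_+$ let $\dist(\beta,\beta')$ be the least $R$ such that $e^{-R}\beta\leq\beta'\leq e^R\beta$. This is a metric. Fix a maximal $1$-separated set $\cZ\subset\bS_+$ and enumerate it. Every point of $\bS_+$ is within distance one of $\cZ$. The metric and the measure $(\det\beta)^{-(d+1)/2}d\beta$ are invariant under $\beta\to c\beta c^*$ for invertible $c$. The ball of radius $R$ about $\bI$ has measure at most $e^{N(1+R)}$, $N=N(d)$. Comparing volumes, we get
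\begin{equation}\label{net}
\#\{\zeta\in\cZ:\dist(\zeta,\beta)\leq R\}\leq e^{N(1+R)},\quad\beta\in\bS_+ .
\end{equation}

Let $T_V$ be the convolution with the centered Gaussian distribution on $\bR^{md}$ with covariance $V$.

\begin{lemma}\label{bellman}
Let $f$ be a Borel function on $\bR^{md}$ with $0<\inf f\leq\sup f<\infty$. For positive definite $V,S$ set
$$
F(y,V,S)=T_V(\log T_Sf)(y).
$$

(i) We have $T_{V+S}\log f\leq F\leq\log T_{V+S}f$.

(ii) Let $\lambda\in(0,1)$ and let $y_s$ be a continuous local martingale. Let $V_s,S_s$ be adapted, positive definite, and such that
$$
dV_s=-(1-\lambda)\,d\langle y\rangle_s,\quad dS_s=-\lambda\,d\langle y\rangle_s .
$$
Then $\exp(\lambda F(y_s,V_s,S_s))$ is a supermartingale.

(iii) Let $c>0$ and let $\Sigma,S'$ be positive definite. If $V,V'\geq c\Sigma$ and $S-S'\geq c\Sigma$, then
$$
F(y',V',S')-F(y,V,S)\leq N(c,md)\big(|y'-y|_\Sigma+|V'+S'-V-S|_\Sigma\big)^2 .
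$$
\end{lemma}

Proof. Assertion (i) is Jensen's inequality. Put $v=\log T_Sf$ and $\Theta=T_V(Dv\,Dv^*)$. The function $F$ is smooth, $F_y=T_VDv$, and the heat equation gives
\begin{equation}\label{deriv}
F_V=\tfrac12F_{yy},\quad F_S=\tfrac12(F_{yy}+\Theta),\quad\text{where}\quad\Theta\geq F_yF_y^* .
\end{equation}
In (ii), It\^o's formula therefore yields $dF=F_y^*\,dy_s-(\lambda/2)\tr(\Theta\,d\langle y\rangle_s)$ and
$$
e^{-\lambda F}de^{\lambda F}=\lambda F_y^*\,dy_s+(\lambda^2/2)\tr\big((F_yF_y^*-\Theta)\,d\langle y\rangle_s\big).
$$
Thus $e^{\lambda F}$ is a bounded local supermartingale, which gives (ii).

In (iii) we may assume that $\Sigma=\bI$. Move linearly from $(y,V,S)$ to $(y',V',S')$ in unit time and put $w=(\tr\Theta)^{1/2}$. Then $|F_y|\leq w$. By placing one derivative on the Gaussian density we also get $|F_{yy}|\leq Nw$. In view of \eqref{deriv}, the derivative of $F$ along the segment is at most
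$$
Nw\big(|y'-y|+|V'+S'-V-S|\big)-cw^2/2 .
$$
It remains to maximize over $w$. \qed

\medskip
Now fix $\theta\in(0,1/2)$ and nonrandom positive definite $m\times m$-matrices $C_k$, $k\geq0$, such that
\begin{equation}\label{theta}
\theta C_k\leq C_{k+1}\leq(1-\theta)C_k .
\end{equation}
Let $t_0<t_1<\dots$ be nonrandom nonnegative times and let $M$ be an $\bR^{md}$-valued continuous local martingale. Suppose that we are given $\cF_{t_k}$-measurable $\xi_k\in\bR^{md}$ and $\beta_k\in\bS_+$ such that $\xi_k\to\xi$ (a.s.) and $\beta_{k+1}\geq\beta_k/2$. Put
$$
q_k=\langle M\rangle_{t_{k+1}}-\langle M\rangle_{t_k},\quad
\eta_k=\xi_{k+1}-\xi_k-(M_{t_{k+1}}-M_{t_k}),
$$
\begin{equation}\label{epsk}
\Gamma_k=C_k\otimes\beta_k,\quad
\eps_k=|\Gamma_k-q_k-\Gamma_{k+1}|_{\Gamma_{k+1}}+|\eta_k|_{\Gamma_{k+1}} .
\end{equation}
One may think of $\xi_k$ and $\Gamma_k$ as forecasts, made at time $t_k$, of the mean and the covariance of $\xi$. Then $\eps_k$ is the relative correction made at step $k$.

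\begin{definition}\label{regular}
Let $K,L\geq1$. A sequence $(\beta_k,\eps_k)$ is {\em $(K,L)$-regular\/} if

(a) $\eps_k\leq K$ for all $k$ and $\sum_k\eps_k^2\leq L$;

(b) $\dist(\beta_k,\bI)\leq L$ for all $k$;

(c) the set of indices splits into at most $L$ intervals in such a way that $\dist(\beta_k,\beta_l)\leq K$ whenever $k,l$ are in the same interval.
\end{definition}

\begin{theorem}\label{fixed}
Let $\Omega_L$ be an event on which $(\beta_k,\eps_k)_{k\geq0}$ is $(K,L)$-regular. There are $p_1\geq2$ and $N$, depending only on $m,d,\theta,K$, such that for any Borel $u\geq0$
\begin{equation}\label{fixedest}
EI_{\Omega_L}u(\xi)\leq e^{NL}(\det C_0)^{-d/(2p_1)}\|u\|_{L_{p_1}(\bR^{md})}.
\end{equation}
\end{theorem}

Proof. {\em Step 1. Labels.} Let $\ell_0$ be the first element of $\cZ$ within distance one of $\beta_0$. Given $\ell_k$, call step $k$ {\em good\/} if
$$
\eps_k\leq1/2,\quad\dist(\beta_{k+1},\ell_k)\leq K+1,
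$$
and in that case put $\ell_{k+1}=\ell_k$. Otherwise call the step {\em bad\/} and let $\ell_{k+1}$ be the first element of $\cZ$ within distance one of $\beta_{k+1}$. The labels $\ell_k$ are $\cF_{t_k}$-measurable, and always $\dist(\beta_k,\ell_k)\leq K+1$.

On $\Omega_L$ at most $4L$ steps have $\eps_k>1/2$. Suppose that step $k$ is bad for the other reason, and let $l\leq k$ be the index at which the current label was chosen. Then $\dist(\beta_l,\beta_{k+1})>K$, so $(l,k+1]$ contains the left end of one of the intervals in (c). Hence the total number $J$ of bad steps is at most $5L$.

Let $\zeta_0=\ell_0$, and let $\zeta_1,\dots,\zeta_J$ be the labels chosen at the bad steps. We call $(\zeta_0,\dots,\zeta_J)$ the {\em word\/} of $\omega$. Since $\beta_{k+1}\geq\beta_k/2$, we have $\zeta_{j+1}\geq e^{-K-3}\zeta_j$, and therefore
$$
R_j:=\dist(\zeta_j,\zeta_{j+1})\leq N+\log\det\zeta_{j+1}-\log\det\zeta_j .
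$$
Summing and using (b), we find
\begin{equation}\label{length}
\dist(\bI,\zeta_0)+\sum_{j<J}(1+R_j)\leq NL .
\end{equation}
There are at most $e^{NL}$ ways to choose $J$ and the integer parts of these distances. By \eqref{net} each choice allows at most $e^{NL}$ words. So it suffices to fix a word satisfying \eqref{length} and prove \eqref{fixedest} for the part $\Omega'$ of $\Omega_L$ on which this word occurs.

{\em Step 2. Test functions.} Let $\mathsf k(y)$ be the probability density on $\bR^{md}$ proportional to $(1+|y|)^{-md-1}$, and for $\zeta\in\bS_+$ set
$$
\cM_\zeta f(y)=\sup_{k\geq0}\int f\big(y+(C_k\otimes\zeta)^{1/2}y'\big)\mathsf k(y')\,dy' .
$$
The density $\mathsf k$ is a mixture of uniform distributions on centered balls. The images of any such ball under $(C_k\otimes\zeta)^{1/2}$ are nested ellipsoids, to which the Vitali covering argument applies. Hence $\|\cM_\zeta f\|_{L_2}\leq N(md)\|f\|_{L_2}$ for $f\geq0$.

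Put
$$
c_0=\theta e^{-K-1}/5,\quad\lambda=\min\big(\theta c_0e^{-K-1}/2,\,1/(md+1)\big),\quad p_1=2/\lambda .
$$
We may assume that $u$ is continuous and has compact support. Take $\iota>0$ and define
$$
f_J=\iota+u^{1/\lambda},\qquad f_j=\cM_{\zeta_j}f_{j+1},\quad j<J .
$$
Then $\|f_0-\iota\|_{L_2}\leq e^{NL}\|u\|_{L_{p_1}}^{1/\lambda}$. Let $F_j$ be the function of Lemma \ref{bellman} built from $f_j$.

Let $j_k$ be the number of bad steps among $0,\dots,k-1$. Let $\Omega^k\in\cF_{t_k}$ be the event that $j_k\leq J$, the labels chosen so far are $\zeta_0,\dots,\zeta_{j_k}$, and $\eps_l\leq K$ for $l<k$. Set
$$
\Sigma_k=C_k\otimes\ell_k,\quad S_k=c_0\Sigma_k,\quad V_k=\Gamma_k-S_k\geq4S_k,
$$
$$
Y_k=I_{\Omega^k}\exp\Big(\lambda F_{j_k}(\xi_k,V_k,S_k)-N_1\sum_{l<k}\eps_l^2-N_2\sum_{j<j_k}(1+R_j)\Big).
$$

{\em Step 3. If $N_1,N_2$ are large enough, $Y_k$ is a supermartingale.} We argue on $\Omega^k$ and write $j=j_k$, $\Sigma=\Sigma_k$. For $s\geq t_k$ put
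$$
y(s)=\xi_k+M_s-M_{t_k},\quad q(s)=\langle M\rangle_s-\langle M\rangle_{t_k},
$$
$$
V(s)=V_k-(1-\lambda)q(s),\quad S(s)=S_k-\lambda q(s).
$$
Let $\tau$ be the least of $t_{k+1}$ and the first time at which $\Gamma_k-q(s)-2S_k$ is not positive definite. On $[t_k,\tau]$ we have $q(s)\leq\Gamma_k\leq e^{K+1}\Sigma$, so that
$$
V(s)\geq S_k,\quad S(s)\geq(1-\theta/2)S_k .
$$
Put $F(s)=F_j(y(s),V(s),S(s))$ and $Y'=Y_ke^{\lambda(F(\tau)-F(t_k))}$. Lemma \ref{bellman} (ii) gives $E_{\cF_{t_k}}Y'\leq Y_k$. It is therefore enough to show that
\begin{equation}\label{onestep}
E_{\cF_\tau}Y_{k+1}\leq Y' .
\end{equation}

Suppose that step $k$ is good. Then
$$
\Gamma_k-q_k\geq\Gamma_{k+1}/2\geq(5/2)S_k,
$$
and hence $\tau=t_{k+1}$. Also $S(\tau)-S_{k+1}\geq(\theta/2)S_k$, $V_{k+1}\geq4\theta S_k$, and $\Gamma_{k+1}\leq N\Sigma$. By Lemma \ref{bellman} (iii)
$$
F_j(\xi_{k+1},V_{k+1},S_{k+1})\leq F(\tau)+N\eps_k^2 .
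$$
Thus $Y_{k+1}\leq Y'$ at a good step if $N_1$ is large.

Suppose that step $k$ is bad and $\Omega^{k+1}$ occurs. Then $j<J$, $\ell_{k+1}=\zeta_{j+1}$, and $\eps_k\leq K$. With $R=1+R_j$ it follows that
\begin{equation}\label{bad}
e^{-NR}\Sigma\leq\Gamma_{k+1}\leq e^{NR}\Sigma,\quad|\eta_k|_\Sigma\leq e^{NR},\quad q_k\leq e^{NR}\Sigma .
\end{equation}
Compare the Gaussian density with a translate of $\mathsf k$, in coordinates where $\Sigma=\bI$. This shows that for every $y$
$$
T_{\Gamma_{k+1}}f_{j+1}(\xi_{k+1})\leq e^{NR}\big(1+|y-\xi_{k+1}|_\Sigma\big)^{md+1}f_j(y).
$$
Take logarithms and integrate in $y$ against the Gaussian distribution with mean $y(\tau)$ and covariance $V(\tau)+S(\tau)\leq N\Sigma$. Both inequalities in Lemma \ref{bellman} (i) then give
$$
F_{j+1}(\xi_{k+1},V_{k+1},S_{k+1})\leq F(\tau)+NR+(md+1)\log\big(1+|M_{t_{k+1}}-M_\tau|_\Sigma\big).
$$
Since $\lambda(md+1)\leq1$, at a bad step we have
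\begin{equation}\label{bad2}
Y_{k+1}\leq Y'e^{(N-N_2)R}\big(1+|M_{t_{k+1}}-M_\tau|_\Sigma\big)I_{q_k\leq e^{NR}\Sigma}
\end{equation}
if $j<J$, and $Y_{k+1}=0$ if $j=J$.

On $\{\tau=t_{k+1}\}$ we thus have $Y_{k+1}\leq Y'$ for either kind of step, provided that $N_2$ is large. On $\{\tau<t_{k+1}\}$ the step is necessarily bad. By stopping $M$ when the condition $q(s)\leq e^{NR}\Sigma$ is about to fail, we see that the $\cF_\tau$-conditional expectation of the product of the last two factors in \eqref{bad2} is at most $e^{NR}$. A further increase of $N_2$ gives \eqref{onestep}.

{\em Step 4.} By Lemma \ref{bellman} (i), \eqref{length}, and the Cauchy--Schwarz inequality,
$$
Y_0\leq I_{\Omega^0}\big(T_{\Gamma_0}f_0(\xi_0)\big)^\lambda\leq\big(\iota+e^{NL}(\det C_0)^{-d/4}\|u\|_{L_{p_1}}^{1/\lambda}\big)^\lambda .
$$
On $\Omega'$ all the events $\Omega^k$ occur, $j_k=J$ for large $k$, and $\Gamma_k\to0$. Since $f_J$ is continuous, on $\Omega'$
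$$
\liminf_{k\to\infty}Y_k\geq e^{-NL}f_J^\lambda(\xi)\geq e^{-NL}u(\xi).
$$
We finish by applying Fatou's lemma and letting $\iota\downarrow0$. \qed

\section{Averages of the coefficients}\label{sec4}

Nothing in this section is random, and the constants depend only on $d$ and $g$. We are given locally integrable functions $a$ and $b$ on $\bR^{1+n}$, with values in the nonnegative symmetric $d\times d$-matrices and in $\bR^d$. Outside the strip $0<t<1$ we suppose that $a=\bI$ and $b=0$.

For $z=(t,x)$ with $0<t\leq1$, a function $\phi$, and $k\in\bZ$ put
$$
a[\phi]_k=\int a(z-2^{-k}\circ z')\phi(z')\,dz',
$$
whenever the integral converges, and define $b[\phi]_k$ in the same way. If $\phi_{(i)}(z')=2^{-i(\kappa+n)}\phi(2^{-i}\circ z')$, then $a[\phi_{(i)}]_k=a[\phi]_{k-i}$.

For $k\geq0$ let $t_k=t-2^{-\kappa k}$ and
$$
C_k=\int_0^{2^{-\kappa k}}\!\!\int_{\bR^n}gg^*\,dz',\quad
q_k=\int_{t_k}^{t_{k+1}}\!\!\int_{\bR^n}(gg^*)(z-z')\otimes a(z')\,dz',
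$$
$$
\eta_k=\int_{t_k}^{t_{k+1}}\!\!\int_{\bR^n}g(z-z')\otimes b(z')\,dz'.
$$
With $\varphi=|\hat g|^2/\|\hat g\|_{L_2}^2$ we set
\begin{equation}\label{beta}
\beta_0=\bI,\quad\beta_{k+1}=\tfrac12\big(\beta_k+a[\varphi]_k\big),
\end{equation}
and we define $\Gamma_k$ and $\eps_k$ by \eqref{epsk}. Since $a[\varphi]_l=\bI$ for $l<0$, we have
$$
\beta_k=a[\psi]_k,\quad\text{where}\quad\psi=\sum_{i\geq1}2^{-i}\varphi_{(i)} .
$$

Let $\Delta_k$ be the diagonal matrix with entries $2^{-kh_i}$. Then $C_k=\Delta_kC_0\Delta_k$, and $C_0-C_1=\int\hat g\hat g^*\,dz$ is positive definite. So \eqref{theta} holds with some $\theta=\theta(g)$. The change of coordinates $\Delta_k^{-1}\otimes\bI$ turns $\Gamma_k$, $\Gamma_{k+1}$, $q_k$, $\eta_k$ into
$$
C_0\otimes\beta_k,\quad C_1\otimes\beta_{k+1},\quad\big(a[\hat g^i\hat g^j]_k\big)_{i,j},\quad2^{-k(\kappa+n)/2}\big(b[\hat g^i]_k\big)_i .
$$
Consequently, for $H_k^{ij}=C_0^{ij}\beta_k-a[\hat g^i\hat g^j]_k-C_1^{ij}\beta_{k+1}$,
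\begin{equation}\label{epsH}
\eps_k\leq N\sum_{i,j}|H_k^{ij}|_{\beta_{k+1}}+N2^{-k/2}\sum_i\big|b[\hat g^i]_k\big|_{\beta_{k+1}} .
\end{equation}
From \eqref{beta} and $|\hat g^i\hat g^j|\leq N\varphi$ we see that always
\begin{equation}\label{Hbdd}
|H_k^{ij}|_{\beta_{k+1}}\leq N .
\end{equation}

We will compare these averages with dyadic ones. For $\tau\in\{0,1\}$ the partitions of the line into the intervals
$$
2^{-j}\big([0,1)+l+(-1)^j\tau/3\big),\quad l\in\bZ,
$$
refine each other as $j\in\bZ$ increases. For each $j$ the endpoints with $\tau=0$ are at distance at least $2^{-j}/3$ from those with $\tau=1$. For $\tau\in\{0,1\}^{1+n}$ and $k\in\bZ$ take the product of such partitions, with $j=\kappa k$ in time and $j=k$ in space. Let $Q_k^\tau(z)$ be the box containing $z$ and let $a_k^\tau(z)$ be the average of $a$ over it. If $U=(-1/6,1/6)^{1+n}$, then
\begin{equation}\label{third}
\begin{gathered}
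z+2^{-k}\circ U\subset Q_k^\tau(z)\quad\text{for some }\tau=\tau(k,z),\\
Q_k^\tau(z)\subset z+2^{3-k}\circ U\quad\text{for all }\tau .
\end{gathered}
\end{equation}

Put
$$
\gamma=2/(2d+1),\quad\Phi(\beta)=(\det\beta)^\gamma,\quad\vartheta=2^{-1/2}.
$$
Since $d\gamma<1$, the function $\Phi$ is concave. Fix $\tau$ for the moment and drop it. Let $\bE_k$ denote averaging over the boxes of level $k$. On each box of level $-1$ the sequence $a_k=\bE_ka$, $k\geq-1$, is a martingale, and $a_{-1}\geq\bI/2$. We measure its fluctuations in two ways.

First, define $e_k\in[0,1]$ by
$$
G_k=(1-\vartheta)\sum_{j\geq0}\vartheta^j\bE_k\Phi(a_{k+j}),\quad e_k^2=1-G_k/\Phi(a_k),
$$
with $e_k=0$ if $\Phi(a_k)=0$.

Second, let $\nu_0=-1$, and let $\nu_{i+1}$ be the first $k>\nu_i$ at which $a_k$ is singular or $\dist(a_k,a_{\nu_i})>1$. The construction stops once $a_k$ is singular; then all later averages are singular as well. Put $v_k=\dist(a_{\nu_{i+1}},a_{\nu_i})$ if $k=\nu_{i+1}$ and $a_k\in\bS_+$, and $v_k=0$ in all other cases. Thus either $v_k=0$ or $v_k>1$, and for $a_k\in\bS_+$
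\begin{equation}\label{coarse}
\dist(a_l,a_k)\leq2+v_{l+1}+\dots+v_k,\quad-1\leq l\leq k .
\end{equation}

\begin{lemma}\label{expo}
There is $c=c(d)>0$ such that
$$
\bE_{-1}\Big[\Phi(a)\exp\Big(c\sum_{k\geq-1}e_k^2\Big)\Big]+\bE_{-1}\Big[\Phi(a)\exp\Big(c\sum_{k\geq-1}v_k\Big)\Big]\leq5\Phi(a_{-1}).
$$
\end{lemma}

Proof. We have $(1-\vartheta)\Phi(a_k)\leq G_k\leq\Phi(a_k)$ and $G_k=(1-\vartheta)\Phi(a_k)+\vartheta\bE_kG_{k+1}$. Hence
$$
\bE_kG_{k+1}=G_k-(\sqrt2-1)e_k^2\Phi(a_k)\leq G_k\exp(-e_k^2/3).
$$
So $G_k\exp(\sum_{l<k}e_l^2/3)$ is a supermartingale. As $a_k\to a$ almost everywhere, Fatou's lemma bounds the first term by $4\Phi(a_{-1})$ if $c\leq1/3$.

Next, the function
$$
\log\Big(1-d\gamma+\gamma\sum_ie^{l_i}\Big)-\gamma\sum_il_i
$$
of $l\in\bR^d$ is convex, vanishes at zero, and is positive elsewhere. It is therefore at least $c\max|l_i|$ when $\max|l_i|\geq1$. This means that
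$$
\Phi(\beta)e^{c\dist(\beta,\bI)}\leq1+\gamma\tr(\beta-\bI)\quad\text{if }\beta\in\bS_+,\ \dist(\beta,\bI)>1 .
$$
Without the exponential factor the inequality holds for all $\beta\geq0$. Apply it to $a_{\nu_i\wedge k}^{-1/2}a_{\nu_{i+1}\wedge k}a_{\nu_i\wedge k}^{-1/2}$ on the set where $a_{\nu_i\wedge k}\in\bS_+$. By the optional sampling theorem the trace term has zero conditional mean. Iterating in $i$, we obtain
$$
\bE_{-1}\Big[\Phi(a_k)\exp\Big(c\sum_{l\leq k}v_l\Big)\Big]\leq\Phi(a_{-1}),
$$
and Fatou's lemma applies again. \qed

\medskip
Call a Borel function $\phi$ an {\em atom\/} if it vanishes outside $U$, $|\phi|\leq1$, and $\int\osc_\eps\phi\,dz\leq\eps$ for $\eps\in(0,1]$. No cancellation is required. A {\em molecule\/} is a sum $\sum_{i\geq0}2^{-i}\phi^i_{(i)}$ in which all $\phi^i$ are atoms. Both classes are convex and symmetric.

\begin{lemma}\label{atom}
Let $\phi$ be an atom, $k\geq-1$, $\tau=\tau(k,z)$, and $a_k^\tau(z)\in\bS_+$. Then
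$$
\pm\Big(a[\phi]_k-a_k^\tau(z)\int\phi\,dz'\Big)\leq Ne_k^\tau(z)\,a_k^\tau(z).
$$
\end{lemma}

Proof. After rescaling and a linear change of coordinates in $\bR^d$ we may assume that $k=0$ and $a_0^\tau(z)=\bI$. All integrals below are over the unit box $Q_0^\tau(z)$. Write $e=e_0^\tau(z)$.

The function $1+\gamma\tr(\beta-\bI)-\Phi(\beta)$ is convex and vanishes at $\bI$ along with its gradient. Its second derivative there in a direction $H$ is
$$
\gamma|H|^2-\gamma^2(\tr H)^2\geq\gamma(1-d\gamma)|H|^2 .
$$
So it dominates a positive multiple of $\min(|\beta-\bI|^2,|\beta-\bI|)$. Therefore
$$
D_j:=\int\min\big(|a_j-\bI|^2,|a_j-\bI|\big)\leq N\Big(1-\int\Phi(a_j)\Big)\leq N2^{j/2}e^2 .
$$

Let $\chi=\phi(z-\cdot)$ and $\chi_j=\bE_j\chi$. Let $o_j$ be the function equal, on each box of level $j$, to the oscillation of $\chi$ over that box. Then $o_j\leq2$ and $\int o_j\leq2^{-j}$. For any $J\geq0$
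$$
\int\chi(a-\bI)=\sum_{j<J}\int(\chi_{j+1}-\chi_j)(a_{j+1}-\bI)+\int(\chi-\chi_J)a .
$$
Since $a\geq0$, the norm of the last term is at most
$$
\int o_J\tr a_J\leq N2^{-J}+N\int o_J|a_J-\bI| .
$$
Also $|\chi_{j+1}-\chi_j|\leq o_j$, and for $l=j,j+1$
$$
\int o_j|a_l-\bI|\leq\|o_j\|_{L_2}D_l^{1/2}+2D_l\leq N\big(2^{-j/4}e+2^{j/2}e^2\big).
$$
Hence $|\int\chi(a-\bI)|\leq N(e+2^{J/2}e^2+2^{-J})$. Choose $J$ so that $e/2<2^{-J}\leq e$, or let $J\to\infty$ if $e=0$. \qed

\begin{lemma}\label{molecule}
The functions $\hat g^i$, $\hat g^i\hat g^j$, $\varphi$, and $\psi$ are constant multiples of molecules.
\end{lemma}

Proof. Let $\phi$ be one of $\hat g^i$, $\hat g^i\hat g^j$, $\varphi$. It satisfies \eqref{tame} with some constant. Put $U_0=U$ and $U_l=(2^l\circ U)\setminus(2^{l-1}\circ U)$ for $l\geq1$. For $l\geq1$ we have $|z|\geq2^l/12$ on $U_l$.

The function $\osc_\eps(\phi I_{U_l})$ is at most $I_{U_l}\osc_\eps\phi$ outside the $\eps$-neighborhood of $\partial U_l$ in the maximum norm, and at most $2\sup_{U_l}|\phi|$ everywhere. Rescaling costs a factor $N^l$. Hence $(\phi I_{U_l})_{(-l)}$ equals $N^{l+1}\exp(-2^l/12)$ times an atom. In particular,
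$$
\phi=N\sum_{l\geq0}4^{-l}\phi^l_{(l)}
$$
with atoms $\phi^l$. Using this representation for $\varphi$, we get
$$
\psi=N\sum_{i\geq1}2^{-i}\Big(\sum_{l<i}2^{-l}\phi^l\Big)_{(i)},
$$
and each inner sum is twice an atom. \qed

\medskip
Let $\mathsf M(z)$ be the supremum of the averages of $\tr a+|b|$ over the boxes $Q_k^\tau(z)$, for all $\tau$ and $k\in\bZ$. Put
$$
c_k(z)=\sum_\tau\big((e_k^\tau(z))^2+v_k^\tau(z)\big).
$$
For $z\in Q$ let $\Lambda(z)$ be the least integer $L\geq1$ such that
\begin{equation}\label{Lambda}
t\geq2^{-L},\quad\mathsf M(z)\leq2^L,\quad\sum_{k\geq-1}c_k(z)\leq L .
\end{equation}
We set $\Lambda(z)=\infty$ if there is no such $L$, or if some $a_k^\tau(z)$ is singular.

\begin{theorem}\label{pathwise}
There are integers $K,N_0\geq1$, depending only on $d$ and $g$, with the following property. If $L$ is an integer and $\Lambda(z)\leq L$, then the sequence $(\beta_k,\eps_k)_{k\geq N_0L}$ is $(K,N_0L)$-regular.
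\end{theorem}

Proof. We drop the argument $z$. By \eqref{third}, for all atoms and molecules $\phi$ and all $k$,
\begin{equation}\label{crude}
|a[\phi]_k|+|b[\phi]_k|\leq N2^L .
\end{equation}
Put $s_k=\sum_\tau a_k^\tau$, and let $\pi_k$ be the average of $a$ over $z+2^{-k}\circ U$. By \eqref{coarse}
\begin{equation}\label{sk}
\dist(s_l,s_k)\leq2+\sum_\tau(v_{l+1}^\tau+\dots+v_k^\tau),\quad-1\leq l\leq k .
\end{equation}
In particular, $s_k\geq e^{-L-3}\bI$.

Take $\eps\in(0,1/2)$, to be fixed below; until then $N$ is independent of $\eps$. Call an index $k\geq2$ {\em calm\/} if $2^L(2/3)^k\leq\eps$ and
$$
c_{k-i}+\dots+c_k\leq\eps^2(1+i)\quad\text{for}\quad0\leq i\leq k+1 .
$$
An index violating the last condition is the right end of an interval over which the average of $c_l$ exceeds $\eps^2$. Proceeding from right to left, we can cover any finite set of such indices by disjoint intervals of this kind. So there are at most $L/\eps^2$ of them, and all but $N(\eps)L$ indices $k\geq0$ are calm.

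Let $k$ be calm. We first claim that, if $\eps$ is small,
\begin{equation}\label{pis}
N^{-1}s_k\leq\pi_k\leq Ns_k .
\end{equation}
The upper bound follows from \eqref{third}. Both $\pi_l$ and $\pi_{l+1}$ have the form $a[\phi]_l$, where $\phi$ is a fixed multiple of an atom and has unit integral. For $l=k-3,k-2,k-1$ we have $c_l\leq4\eps^2$. By Lemma \ref{atom} both matrices then lie between $1/2$ and $3/2$ times $a_l^{\tau(l,z)}$. Thus $\pi_l\leq3\pi_{l+1}$, and by \eqref{third} we get $s_k\leq N\pi_{k-3}\leq N\pi_k$.

Next, put $\rho_l=c_l^{1/2}s_l$ for $l\geq-1$ and $\rho_l=2^L\bI$ for $l<-1$. Lemma \ref{atom} and \eqref{crude} show that for all atoms $\phi$ and all $l$
$$
\pm\Big(a[\phi]_l-\pi_l\int\phi\Big)\leq N\rho_l,\quad\pm(\pi_{l+1}-\pi_l)\leq N\rho_l .
$$
Summing, for a molecule $\phi$ we obtain
$$
\pm\Big(a[\phi]_k-\pi_k\int\phi\Big)\leq N\sum_{i\geq0}2^{-i}\rho_{k-i}.
$$
Since $k$ is calm and $\eps^2<\log(4/3)$, inequality \eqref{sk} gives $s_{k-i}\leq N(4/3)^is_k$ for $0\leq i\leq k+1$. In particular, $\bI\leq2s_{-1}\leq N(4/3)^ks_k$. Therefore
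\begin{equation}\label{key}
\pm\Big(a[\phi]_k-\pi_k\int\phi\Big)\leq N\hat e_ks_k,\quad
\hat e_k:=\sum_{i=0}^{k+1}(2/3)^ic_{k-i}^{1/2}+2^L(2/3)^k .
\end{equation}
Here $\hat e_k\leq N\eps$. Apply \eqref{key} to $\psi$ and fix $\eps$ so small that $\pi_k/2\leq\beta_k\leq2\pi_k$. Then
\begin{equation}\label{betas}
\dist(\beta_k,s_k)\leq N\quad\text{for calm }k .
\end{equation}

Now we check Definition \ref{regular}. At a calm index $c_k<1$, so all $v_k^\tau$ vanish. By \eqref{sk} and \eqref{betas}, $\dist(\beta_l,\beta_k)\leq N$ within any run of consecutive calm indices. These runs and the remaining single indices form at most $NL$ intervals, which gives (c).

We have $\beta_k\leq N2^L\bI$ by \eqref{crude}. For $k=0$ and for calm $k$ we have $\beta_k\geq N^{-1}e^{-L}\bI$. There are at most $NL$ other indices, and $\beta_{k+1}\geq\beta_k/2$. Hence $\dist(\beta_k,\bI)\leq NL$ for all $k\geq0$, which gives (b).

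Finally, $H_k^{ij}=a[\phi]_k$ for
$$
\phi=C_0^{ij}\psi-\hat g^i\hat g^j-C_1^{ij}(\psi+\varphi)/2 .
$$
This is a multiple of a molecule and its integral is zero. By \eqref{key} and \eqref{betas}, $|H_k^{ij}|_{\beta_{k+1}}\leq N\hat e_k$ for calm $k$. By Young's inequality the sum of $\hat e_k^2$ over calm $k$ is at most $NL$. Together with \eqref{Hbdd} this shows that the first term on the right in \eqref{epsH} is bounded by $N$, and that the sum of its squares is at most $NL$. By \eqref{crude} and (b) the second term is at most $e^{NL}2^{-k/2}$. This is less than $2^{-k/4}$ for $k\geq N_0L$ if $N_0$ is large, and (a) follows. \qed

\section{Green's functions}\label{sec5}

{\bf Proof of Theorem \ref{main}.} There is nothing to prove if $A=0$. Otherwise we divide $X$, $X_0$, $\sigma$, and $b$ by $(A+B^2)^{1/2}$ and reduce the matter to the case $A+B^2=1$. Extend $a$ by $\bI$ and $b$ by zero outside the strip, and apply the constructions of Section \ref{sec4} to each path.

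{\em Step 1.} We claim that
\begin{equation}\label{tail}
E\int_Q\Phi(a)I_{\Lambda\geq L}\,dz\leq Ne^{-L/N},\quad L=1,2,\dots
\end{equation}
If the average of $a$ over a box is singular, then $\Phi(a)=0$ almost everywhere in this box. Such boxes can be ignored, and we need only examine the three conditions in \eqref{Lambda}.

If the third one fails, then one of the $2^{n+2}$ sums $\sum_k(e_k^\tau)^2$, $\sum_kv_k^\tau$ exceeds $2^{-n-2}L$. The cube $Q$ meets at most $N$ boxes of level $-1$, and $E\Phi(a_{-1}^\tau)\leq N$. So Lemma \ref{expo} and Chebyshev's inequality give the required bound for this part.

The set where one of the first two conditions fails has $P\times dz$-measure at most $N2^{-L}$. For boxes of level $k\geq-1$ this follows from Doob's maximal inequality. For the others it follows from the fact that the expected average of $(\tr a+|b|)I_{0<t<1}$ over a box of level $k<-1$ is at most $N2^{\kappa k}$. Since $\Phi(a)\leq(\tr a)^{d\gamma}$ and $d\gamma<1$, H\"older's inequality completes the proof of \eqref{tail}.

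{\em Step 2.} Fix a point $z\in Q$ at which the integrals in \eqref{field} exist, and an integer $L\geq1$ with $t\geq2^{-L}$. Let $M_s$ be the stochastic integral in \eqref{field} taken over $t'\leq s\wedge t$. For $k\geq N_0L$ we have $t_k\geq0$. Let $\xi_k$ be the right-hand side of \eqref{field} with the integration restricted to $t'\leq t_k$. Then $\xi_k\to X(z)$, and the quantities $q_k,\eta_k$ of Sections \ref{sec3} and \ref{sec4} coincide. The matrix $a[\varphi]_k$ involves only the values of $a$ at times before $t_{k+1}$, so $\beta_k$ is $\cF_{t_k}$-measurable.

By Theorem \ref{pathwise} we may apply Theorem \ref{fixed} to the event $\{\Lambda(z)\leq L\}$, with indices starting from $N_0L$. Since $\det C_{N_0L}\geq e^{-NL}$, we get
\begin{equation}\label{onez}
EI_{\Lambda(z)\leq L}u(X(z))\leq e^{NL}\|u\|_{L_{p_1}},
\end{equation}
where $p_1=p_1(d,g)$. If $t<2^{-L}$, the left-hand side is zero.

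{\em Step 3.} Let $r=p/p_1\geq2d+2$. Use \eqref{onez} with $u=f^r(z,\cdot)$ and integrate over $Q$:
$$
E\int_QI_{\Lambda\leq L}f^r(z,X(z))\,dz\leq e^{NL}\int_Q\|f(z,\cdot)\|_{L_p}^r\,dz\leq e^{NL}\|f\|_{L_p}^r .
$$
We have $(\det a)^{1/(d+1)}=\Phi^{1/s}(a)$ with $s=(2d+2)/(2d+1)$, and $1/s+1/r\leq1$. By \eqref{tail}, $\Lambda$ is finite almost everywhere on $\{\det a>0\}$. Splitting according to the value of $\Lambda$ and using H\"older's inequality, we bound the left-hand side of \eqref{mainest} by
$$
\sum_{L\geq1}\big(Ne^{-L/N}\big)^{1/s}e^{NL/r}\|f\|_{L_p}.
$$
For $r\geq r_0(d,g)$ the series converges, with a bound independent of $r$. \qed

\medskip
By duality and Fubini's theorem we obtain the following.

\begin{corollary}
The Green's measure
$$
\Gamma\to E\int_Q(\det a(z))^{1/(d+1)}I_\Gamma(z,X(z))\,dz
$$
on $Q\times\bR^{md}$ has a density in $L_{p_0/(p_0-1)}$. For almost every $z$ the distribution of $X(z)$ on the event $\{\det a(z)>0\}$ is absolutely continuous.
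\end{corollary}

The next statement is the counterpart of the estimates of \cite{Kr23} for moderated drift. Unlike there, the drift is measured over the whole box and not up to an exit time. No smallness is required.

\begin{corollary}
Suppose that $\delta\bI\leq a\leq\delta^{-1}\bI$ for some $\delta>0$. Let $Q_\rho(z_0)=z_0+\rho\circ Q$ lie in the strip $0<t<1$, where $z_0=(t_0,x_0)$. Assume that for a constant $\bar b$ and each $x$
$$
E_{\cF_{t_0}}\int_{Q_\rho(t_0,x)}|b|\,dz\leq\bar b\rho^{(\kappa+n)/2}.
$$
Then for $p\in[p_0,\infty)$, $h=h_1+\dots+h_m$, and Borel $f\geq0$
$$
E_{\cF_{t_0}}\int_{Q_\rho(z_0)}f(z,X(z))\,dz\leq N(d,g,\delta,\bar b)\,\rho^{\kappa+n-(\kappa+n+dh)/p}\|f\|_{L_p}.
$$
\end{corollary}

Indeed, condition on an event in $\cF_{t_0}$ and include the integrals over $t'\leq t_0$ in $X_0$. The field with components $\rho^{-h_i}X^i(z_0+\rho\circ z)\in\bR^d$ again has the form \eqref{field}, with $d\delta\leq A\leq d/\delta$ and $B\leq\bar b$.

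\section{Equations with measurable coefficients}

In this section $\sigma(z,y)$ and $b(z,y)$ are nonrandom bounded Borel functions on $[0,1]\times\bR^n\times\bR^{md}$, $a=\sigma\sigma^*$, and $X_0$ is a nonrandom continuous function. We consider the equation
\begin{equation}\label{eq}
X(z)=X_0(z)+\int_0^t\!\!\int_{\bR^n}g(z-z')\otimes\big(\sigma(z',X(z'))\,W(dz')+b(z',X(z'))\,dz'\big).
\end{equation}
It includes \eqref{she}, \eqref{sve}, the stochastic wave equation on the line, and the corresponding systems. Other finite time intervals reduce to $[0,1]$ by scaling.

We will use the H\"older continuity of $X-X_0$. Let $h_*=\min h_i$. By Assumption \ref{kernel}, a translation by a vector $z'$ changes $gI_{2^{-\kappa(k+1)}<t\leq2^{-\kappa k}}$, $k\geq0$, by at most
$$
N2^{-kh_*}\min(1,2^{\kappa k}|z'|)^{1/2}
$$
in $L_1$ and in $L_2$. Sum over $k$ and use the Burkholder--Davis--Gundy inequality. We find $\mu=\mu(g)>0$ such that, for any solution and any $l\geq2$,
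\begin{equation}\label{holder}
E|(X-X_0)(z)-(X-X_0)(z')|^l\leq N|z-z'|^{\mu l}.
\end{equation}
Here $N$ depends only on $l,d,g$ and the bounds of $\sigma$ and $b$.

\begin{theorem}\label{existence}
Suppose that there is an open set $O\subset\bR^{md}$ such that

(i) $\det a(z,y)$ is bounded away from zero, uniformly in $z$, for $y$ in each compact subset of $O$;

(ii) for each $z$ the functions $a(z,\cdot)$ and $b(z,\cdot)$ are continuous at every point outside $O$.

Then on some filtered probability space there exist a white noise $W$ and a continuous adapted field $X$ satisfying \eqref{eq}. In particular, this holds for all bounded Borel $\sigma,b$ such that $a\geq\delta\bI$ for some $\delta>0$.
\end{theorem}

Proof. With Theorem \ref{main} at hand we can follow the scheme of Skorokhod and Krylov (Section 2.6 of \cite{Kr77}). For $\nu=1,2,\dots$ mollify $a$ and $b$ in $y$ with a standard nonnegative kernel of radius $1/\nu$, and add $\bI/\nu$ to the first function. Call the results $a_\nu,b_\nu$ and put $\sigma_\nu=a_\nu^{1/2}$. These coefficients are uniformly bounded, and each of them is Lipschitz in $y$. The corresponding equations have solutions $X_\nu$ by successive approximations.

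We identify a white noise with its Brownian sheet. By \eqref{holder} and Skorokhod's representation theorem we may pass to a subsequence and to another probability space, on which $(X_\nu,W_\nu)\to(X,W)$ locally uniformly (a.s.). The increments of $W_\nu$ after any time are independent of the past of $(X_\nu,W_\nu)$, and this property passes to the limit. So $W$ is a white noise relative to the filtration generated by $(X,W)$.

Let $(\phi_\nu,\phi)$ be either $(\sigma_\nu,a^{1/2})$ or $(b_\nu,b)$, and let $Q'=Q+(0,x)$. We claim that
\begin{equation}\label{conv}
\phi_\nu(z,X_\nu(z))\to\phi(z,X(z))\quad\text{in measure on }\Omega\times Q' .
\end{equation}
On the set where $X(z)\notin O$ the convergence holds pointwise by (ii).

Let $O'$ be an open set with compact closure in $O$. By (i), $\det a_\nu$ is bounded away from zero on $Q'\times O'$, uniformly for large $\nu$. For these $\nu$ Theorem \ref{main} gives
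$$
E\int_{Q'}I_\Gamma(z,X_\nu(z))\,dz\leq N|\Gamma|^{1/p_0}
$$
for Borel $\Gamma\subset Q'\times O'$, with $N$ independent of $\nu$ and $\Gamma$. The same bound holds for $X$, first for open $\Gamma$ by Fatou's lemma and then for all $\Gamma$.

Since $\phi_\nu\to\phi$ almost everywhere, the theorems of Egorov and Lusin provide a compact set $F\subset Q'\times O'$, with complement of arbitrarily small measure $\eps$, on which $\phi$ is continuous and the convergence is uniform. Where $X(z)\in O'$, we have $X_\nu(z)\in O'$ for large $\nu$. There both $(z,X(z))$ and $(z,X_\nu(z))$ lie in $F$, outside a set of measure at most $2N\eps^{1/p_0}+o(1)$. Letting $\nu\to\infty$, $\eps\downarrow0$, and $O'\uparrow O$, we get \eqref{conv}.

By dominated convergence, for each $z$ the integrands of the stochastic integrals converge in $L_2(P\times dz')$, and those of the ordinary integrals converge in $L_1(P\times dz')$. Stochastic integrals converge in probability whenever the noises converge in probability and the predictable integrands converge in $L_2$ in probability (Skorokhod's lemma; see Lemma 2.1 of \cite{DGT}). So $X$ satisfies \eqref{eq} with $a^{1/2}$ in place of $\sigma$. Finally, write $\sigma=a^{1/2}\mathsf u$ with a Borel orthogonal matrix $\mathsf u(z,y)$. Then $\mathsf u^*(z,X(z))\,W(dz)$ is a white noise, and with it $X$ satisfies \eqref{eq}. \qed

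\begin{example}
Some restriction on the set where $\sigma$ degenerates is necessary. Take $m=d=1$, $X_0=0$, $b=0$, and $\sigma(y)=I_{y=0}$. For any solution, Theorem \ref{main} with $f=I_{y=0}$ shows that $\sigma(X)=0$ almost everywhere. Then \eqref{eq} gives $X=0$, so that $\sigma(X)=1$. Thus there is no solution.
\end{example}

Our last result concerns every point $z$. Its hypothesis allows the modulus of continuity $|\log r|^{-\alpha}$ with any $\alpha>1/2$. By \cite{FK}, continuity alone would not suffice.

\begin{theorem}\label{dini}
Let $X_0$ be locally H\"older continuous for $t>0$. Suppose that $a(z,y)$ has a nondecreasing modulus of continuity $\varpi$ in $(z,y)$ with
$$
\int_0^1\varpi^2(r)\,\frac{dr}r<\infty .
$$
Then for any solution of \eqref{eq} and every $z$ with $0<t\leq1$, the distribution of $X(z)$ is absolutely continuous on the set $\{y:\det a(z,y)>0\}$.
\end{theorem}

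Proof. Use the notation of Section \ref{sec4} for the fields $a(\cdot,X)$ and $b(\cdot,X)$. Put $\bar a=a(z,X(z))$ and $\varpi_k=|a(\cdot,X)-\bar a|[\varphi]_k$. By \eqref{holder}, $X$ is H\"older continuous near $z$ (a.s.). Splitting the integral at $|z'|=2^{k/2}$, we find $\mu'>0$ such that, for all large $k$,
$$
\varpi_k\leq\varpi(2^{-\mu'k})+N\exp(-2^{k/2}).
$$
So $\varpi_k$ is square summable, and by \eqref{beta} so is $|\beta_k-\bar a|$. Since $C_0^{ij}-C_1^{ij}=\int\hat g^i\hat g^j$, the sequences $|H_k^{ij}|$ are square summable as well.

On the event $\{\det\bar a>0\}$ the sequence $\beta_k$ thus converges in $\bS_+$, and $\sum\eps_k^2<\infty$ by \eqref{epsH}. Fix $k_0$ with $t_{k_0}\geq0$. On that event $(\beta_k,\eps_k)_{k\geq k_0}$ is $(K,L)$-regular for some random integers $K,L$. For each pair $(K,L)$ apply Theorem \ref{fixed}, with $M$ and $\xi_k$ as in Section \ref{sec5} and with $u$ the indicator of a set of Lebesgue measure zero. Summing over the pairs gives the assertion. \qed

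\end{document}
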